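# A short proof of Potts zero-freeness at and below 11Δ/6

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shao and Shi proved that for $q\ge 11\Delta/6$ the antiferromagnetic Potts partition function of graphs of maximum degree at most $\Delta$ has no zeros near $[0,1]$, uniformly over graphs and pinnings. We prove this by one elementary induction, without Markov chains, couplings or separators. The proof works whenever $q>\Delta+\frac2e(\Delta-1)$, in particular for $q\ge1.736\Delta$.

## 1. Introduction

Let $G=(V,E)$ be a finite simple graph and let $\tau:\Lambda\to[q]$ be a pinning of $\Lambda\subseteq V$, not necessarily proper. Let $m_G(\sigma)$ count the monochromatic edges of a colouring $\sigma$, and let $m_G(\tau)$ count those inside $\Lambda$. The normalized pinned partition function is the polynomial
$$
\widehat Z_G^\tau(z)=\sum_{\sigma:V\to[q],\ \sigma|_\Lambda=\tau} z^{\,m_G(\sigma)-m_G(\tau)} .
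$$

**Theorem 1.** *Let $\Delta\ge2$ and $q>\Delta+\frac2e(\Delta-1)$ be integers. There is $\varepsilon=\varepsilon(q,\Delta)>0$ such that, for every finite simple graph $G$ of maximum degree at most $\Delta$ and every pinning $\tau$,*
$$
\widehat Z_G^\tau(z)\ne0\qquad\text{whenever }\operatorname{dist}(z,[0,1])<\varepsilon .
$$
*Hence the usual pinned partition function $z^{m_G(\tau)}\widehat Z_G^\tau(z)$ has no zero in this region if $\tau$ is proper or empty. Otherwise its only zero there is $z=0$, with multiplicity $m_G(\tau)$.*

### Previous results

Zero-freeness was proved for $q\ge e\Delta+1$ (near $[0,1)$) by Bencs, Davies, Patel and Regts [BDPR]. Liu, Sinclair and Srivastava [LSS] reached $q\ge2\Delta$, and about $1.763\Delta$ on triangle-free graphs. Bencs, Berrekkal and Regts [BBR] simplified the proof for $2\Delta$ and reached $1.998\Delta$.

Shao and Shi [SS, Theorem 1.1] proved the conclusion of Theorem 1 for $q\ge11\Delta/6$. Their appendix, relying on a companion article and on Carlson and Vigoda [CV], extends this to $q\ge(11/6-1/84000)\Delta$, and to $q\ge1.809\Delta$ when $\Delta\ge125$. I know of no other route to zero-freeness at $11\Delta/6$. Their proof has three parts:

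1. A separator argument turns coupling independence into zero-freeness, with separate inductions near $0$ and away from $0$. (They report related independent work by Liu, Wang, Yin, Yoshida, Yu and Zhang.)
2. Coupling independence is derived from a soft version of Vigoda's flip dynamics [V], through a case analysis with six flip probabilities.
3. The case $q=11\Delta/6$ uses a theorem of Chen, Feng, Guo, Zhang and Zou [CFGZZ].

For sampling, Yang [Y] recently proved a spectral gap for Glauber dynamics when $q\ge(1+1/e+\gamma)\Delta$, with $\gamma>0$ fixed and $\Delta$ large. I know of no derivation of zero-freeness from that result.

### What is new

Sections 2 and 3 prove Theorem 1 from scratch, with none of the three ingredients above. All points of $[0,1]$ are treated alike. Since $1+2/e<1.736<11/6$, the theorem contains [SS, Theorem 1.1] in full and improves the zero-freeness thresholds listed above.

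Section 4 is not needed for Theorem 1. It shows that our one analytic lemma also gives a short proof of the transfer theorem [SS, Theorem 3.1], under weaker hypotheses.

### The idea

We bound how much a pinned leaf affects the response of $\log Z$ to a small complex perturbation. Suppose each leaf has effect at most $\eta$. Then pinning a vertex has effect at most about $\Delta\eta$.

Take $z$ near $0$ for illustration. Let $\alpha_a$ be the probability, with $v$ deleted, that colour $a$ is missing from the neighbourhood of $v$. Let $S\ge q-\Delta$ be the expected number of missing colours. A leaf of colour $a$ at $v$ has roughly $\alpha_a/S$ times the effect of pinning $v$ to $a$. Using only $\alpha_a\le1$ gives the classical threshold $2\Delta$. We add two observations.

- Pinning $v$ to $a$ differs from deleting $v$ by at most $\Delta\eta\log(1/\alpha_a)$, and $\alpha\log(1/\alpha)\le1/e$. Recolouring a leaf involves two colours, which gives the constant $2/e$.
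- Deleting $v$ has little effect unless $S$ is well above its minimum. In that case the classical bound is already good enough.

The framework of splitting a pinned vertex into leaves and inducting on perturbed log-ratios comes from [GK, GKM, LSS, BBR]. Lemma 2 is a first-order form of the perturbation steps in [LSS, BBR, SS]. The first observation is modelled on the amortization familiar from the hard-core model [W] and from [LY], and was prompted by Yang's view of colour classes as hard-core models [Y].

## 2. Instances and an averaging lemma

In this section we only need $q\ge\Delta+1$. An *instance* $I$ is a finite simple graph of maximum degree at most $\Delta$ together with a pinning. Unpinned vertices are *free*. Write $Z_I$ for its normalized partition function, in which only monochromatic edges with a free endpoint are counted. For a free vertex $v$ and $c\in[q]$:

- $I^{v=c}$ is obtained by pinning $v$ to $c$.
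- If $\deg v\le\Delta-1$, then $I+vc$ is obtained by attaching to $v$ a new leaf pinned to $c$.

We also allow a dummy colour $0$, by setting $I^{v=0}:=I-v$ and $I+v0:=I$.

If $v$ has $\nu_c$ pinned neighbours of colour $c$, then
$$
Z_I=\sum_{c\in[q]}z^{\nu_c}Z_{I^{v=c}}. \tag{1}
$$
If $u_1,\dots,u_j$ are the free neighbours of $v$, then splitting $v$ into leaves gives
$$
Z_{I^{v=c}}=Z_{(I-v)+u_1c+\dots+u_jc}\qquad(0\le c\le q). \tag{2}
$$
Every colouring of $I-v$ leaves at least $q-\deg v\ge 1$ colours unused on the neighbours of $v$. So for $x\in[0,1]$,
$$
Z_I(x)\ge(q-\deg v)\,Z_{I-v}(x),\qquad Z_{I-v}(x)\ge Z_{I^{v=c}}(x). \tag{3}
$$
Thus deleting or pinning a free vertex never increases $Z_I(x)$, and clearly neither does attaching a leaf. Deleting all free vertices shows that $Z_I(x)\ge1$.

Fix $x\in[0,1]$ and a small $\eta>0$, and let $D=\{z\in\mathbb C:|z-x|<\eta^2\}$. If $Z_I$ has no zero in $D$, let
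$$
h_I(z)=\log\frac{Z_I(z)}{Z_I(x)}
$$
be the holomorphic branch on $D$ that vanishes at $x$. All estimates on these functions are pointwise on $D$.

**Lemma 2.** *Let $A\ge1$ and $\eta\le1/(4A)$. Suppose $Z_I=\sum_jw_jZ_{I_j}$ is a finite sum, where the $w_j$ are polynomials, $w_j(x)\ge0$ and $Z_{I_j}(x)\le Z_I(x)$. Suppose that on $D$ no $Z_{I_j}$ vanishes, and*
$$
|h_{I_j}-h_{I_l}|\le A\eta\ \text{ for all }j,l,\qquad \sum_j|w_j(z)-w_j(x)|\le A\eta^2 .
$$
*Then $Z_I$ has no zero in $D$, and*
$$
\Big|h_I-\sum_j\pi_jh_{I_j}\Big|\le6A^2\eta^2,\qquad\text{where }\pi_j=\frac{w_j(x)Z_{I_j}(x)}{Z_I(x)} .
$$

*Proof.* The $\pi_j$ form a probability vector. Put $\bar h=\sum_j\pi_jh_{I_j}$ and $g_j=h_{I_j}-\bar h$, so that $\sum_j\pi_jg_j=0$ and $|g_j|\le A\eta\le\frac14$. Then $Z_I(z)/Z_I(x)=e^{\bar h}(1+R)$, where
$$
R=\sum_j\pi_j\,(e^{g_j}-1-g_j)+\sum_j\big(w_j(z)-w_j(x)\big)\frac{Z_{I_j}(x)}{Z_I(x)}\,e^{g_j}.
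$$
Hence $|R|\le A^2\eta^2+2A\eta^2\le3A^2\eta^2<\frac12$. So $Z_I\ne0$ on $D$ and $h_I=\bar h+\operatorname{Log}(1+R)$, with $|\operatorname{Log}(1+R)|\le2|R|$. ∎

We write $X\approx Y$ for $|X-Y|\le K\eta^2$, and $X\lesssim Y$ for $X\le Y+K\eta^2$. Here $K$ depends only on $q$ and $\Delta$, and $\eta$ is small enough in terms of $q$ and $\Delta$.

Whenever we use Lemma 2, the $I_j$ arise from $I$ by the operations above, so $Z_{I_j}(x)\le Z_I(x)$. There are boundedly many weights $w_j$, taken from a fixed finite list of polynomials that are nonnegative on $[0,1]$. So, with $A$ a large enough constant, we only need to check that the $h_{I_j}$ exist and differ by $O(\eta)$.

## 3. Proof of Theorem 1

Put $d=\Delta-1$ and $k=q-\Delta$. The hypothesis says $k>2d/e$, and in particular $k\ge1$. Theorem 1, with $\varepsilon=\eta^2$, follows from part (a) of the next statement.

**Proposition 3.** *There is $\eta=\eta(q,\Delta)>0$ such that for every $x\in[0,1]$ and every instance $I$:*

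*(a) $Z_I$ has no zero in $D$;*

*(b) $|h_{I+va}-h_{I+vb}|\le\eta$ for every free vertex $v$ of degree at most $d$ and all $a,b\in\{0,\dots,q\}$.*

*Proof.* We induct on the number of free vertices. If there are none, then $Z_I=1$ and (b) is vacuous. Assume (a) and (b) for all instances with fewer than $n$ free vertices. Let $I$ have at most $n$ free vertices, let $v$ be one of them, and write
$$
h_c=h_{I^{v=c}},\qquad \alpha_c=\frac{Z_{I^{v=c}}(x)}{Z_{I-v}(x)}\in(0,1]\qquad(0\le c\le q).
$$
Since the pair $(I,v)$ is arbitrary, each estimate below can be reused for other such pairs once it is proved.

**Step 1: nonvanishing.** Change the leaves in (2) from colour $a$ to colour $b$ one at a time. By the inductive hypothesis (b),
$$
|h_a-h_b|\le\eta\deg v\qquad(0\le a,b\le q).
$$
Lemma 2, applied to (1), now proves (a) and gives
$$
h_I\approx\sum_{c\in[q]}p_ch_c,\qquad p_c=\frac{x^{\nu_c}Z_{I^{v=c}}(x)}{Z_I(x)}. \tag{4}
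$$
From now on assume $\deg v\le d$, and put $\delta=d\eta$. Then
$$
|h_a-h_b|\le\delta,\qquad |h_a-h_I|\lesssim\delta\qquad(0\le a,b\le q). \tag{5}
$$

**Step 2: pinning $v$ versus deleting it.** Let $r_a=(1-x)p_a$ for $a\in[q]$, and let $r_0=0$. Attaching a leaf of colour $a$ to $v$ multiplies the term $c=a$ of (1) by $z$. So $Z_{I+va}(x)=(1-r_a)Z_I(x)$, and comparing (4) for $I$ and for $I+va$ gives
$$
(1-r_a)\,h_{I+va}\approx h_I-r_ah_a. \tag{6}
$$
Equivalently, $h_I-h_{I+va}\approx r_a(h_a-h_{I+va})$. By (4), $h_{I+va}$ is within $O(\eta^2)$ of a convex combination of the $h_c$, so $|h_a-h_{I+va}|\lesssim\delta$. Since $r_a\le-\log(1-r_a)$, we obtain
$$
|h_I-h_{I+va}|\lesssim\delta\log\frac{Z_I(x)}{Z_{I+va}(x)} .
$$
Apply this to each of the at most $d$ successive leaf attachments in (2). The logarithms telescope, and so
$$
|h_c-h_0|\lesssim\delta\log(1/\alpha_c)\qquad(0\le c\le q). \tag{7}
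$$

**Step 3: leaving $v$ free versus deleting it.** By (3), the ratio $S=Z_I(x)/Z_{I-v}(x)$ is at least $q-d=k+1$. Put $y=1-(k+1)/S\in[0,1)$. We claim that
$$
|h_I-h_0|\lesssim3y\delta. \tag{8}
$$

Let $v_1,\dots,v_m$ be all the neighbours of $v$, free or pinned, so $m\le d$. Given a colouring of $I-v$ and a colour $c\in[q]$ for $v$, the edges at $v$ have weight $\prod_i(1-t_i)$, where $t_i=(1-z)\mathbf 1[v_i\text{ has colour }c]$. Using the identity $\prod_j(1-t_j)=1-\sum_jt_j\prod_{l<j}(1-t_l)$ twice gives
$$
\prod_i(1-t_i)=1-\sum_it_i+\sum_{i<j}t_it_j\prod_{l<i}(1-t_l).
$$
Sum over $c$ and over the weighted colourings of $I-v$. Each $v_i$ has exactly one colour, so
$$
Z_I=\big(q-m(1-z)\big)Z_{I-v}+\sum_{c\in[q]}\sum_{i<j}(1-z)^2z^{\gamma_{cij}}Z_{I_{cij}}. \tag{9}
$$
Here we omit the terms in which $v_i$ or $v_j$ is already pinned to a colour other than $c$. The instance $I_{cij}$ is obtained from $I-v$ by attaching a leaf of colour $c$ to every free $v_l$ with $l<i$, and then pinning $v_i$ and $v_j$ to $c$ if they are free. The exponent $\gamma_{cij}\le3d$ counts the pinned $v_l$ of colour $c$ with $l<i$, together with the monochromatic edges that lose their last free endpoint.

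In passing from $I-v$ to $I_{cij}$, each of the at most $d$ leaves changes $h$ by at most $\eta$, by the inductive hypothesis (b) with $b=0$. The vertices $v_i$ and $v_j$ have lost the neighbour $v$ and received no leaf, so their degrees are at most $d$. By (5), each of the at most two pinnings changes $h$ by $\lesssim\delta$. Therefore
$$
|h_{I_{cij}}-h_0|\lesssim3\delta .
$$
Now apply Lemma 2 to (9). The first term has probability $(q-m(1-x))/S\ge(k+1)/S=1-y$, so the others have total probability at most $y$. This proves (8).

**Step 4: contraction.** We have $r_a\le\alpha_a/S\le1/(k+1)$. Hence
$$
\frac{r_a}{1-r_a}\le\frac{\alpha_a}{S}\cdot\frac{k+1}{k}=\frac{1-y}{k}\,\alpha_a ,
$$
and we may write $\frac{r_a}{1-r_a}=\frac{1-y}{k}s_a$ with $0\le s_a\le\alpha_a\le1$. Dividing (6) by $1-r_a\ge\frac12$ gives $h_I-h_{I+va}\approx\frac{r_a}{1-r_a}(h_a-h_I)$. Thus
$$
h_{I+vb}-h_{I+va}\approx\frac{1-y}{k}\,B,\qquad B=s_a(h_a-h_I)-s_b(h_b-h_I). \tag{10}
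$$
By symmetry assume $s_a\ge s_b$. We bound $B$ in two ways.

First, $B=s_b(h_a-h_b)+(s_a-s_b)(h_a-h_I)$, so (5) gives the classical bound $|B|\lesssim\delta$.

Second, $B=s_a(h_a-h_0)-s_b(h_b-h_0)+(s_a-s_b)(h_0-h_I)$. By (7), (8) and $s_c\le\alpha_c$,
$$
|B|\lesssim\delta\Big[\Big(s_a\log\frac1{s_a}+3ys_a\Big)+\Big(s_b\log\frac1{s_b}-3ys_b\Big)\Big]
\le\delta\,(e^{3y-1}+e^{-3y-1})=\frac{2\delta}{e}\cosh3y .
$$
Here $s\log(1/s)$ is $0$ at $s=0$, and we used $\max_{s\ge0}\,(s\log(1/s)+\theta s)=e^{\theta-1}$ for real $\theta$.

These two bounds give $(1-y)|B|\lesssim2\delta/e$:

- If $y\ge\frac4{15}$, use the first bound and $1-y\le\frac{11}{15}<\frac2e$.
- If $y\le\frac4{15}$, use the second bound and $(1-y)\cosh3y\le1$. This inequality holds because the left side is convex on $[0,\frac4{15}]$, with second derivative $9(1-y)\cosh3y-6\sinh3y>0$. Its endpoint values are $1$ and $\frac{11}{15}\cosh\frac45<\frac{11}{15}\cdot1.35<1$.

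Substituting into (10),
$$
|h_{I+va}-h_{I+vb}|\le\frac{2d}{ek}\,\eta+K\eta^2 .
$$
The constant $K$ arises from boundedly many uses of Lemma 2, starting from the error-free hypothesis (b). It therefore depends only on $q$ and $\Delta$, and not on $n$, $x$ or $\eta$. Since $2d/(ek)<1$, we may fix $\eta$ in advance so small that the right side is at most $\eta$. This proves (b), and with it Proposition 3 and Theorem 1. ∎

## 4. Addendum: the transfer theorem

The *Gibbs law* of an instance $I$ at $x\in[0,1]$ gives each colouring of the free vertices probability proportional to its term in $Z_I(x)$. A class $\mathcal G$ has *coupling independence at $x$* if there is $C<\infty$ with the following property. For every instance $I$ on a graph in $\mathcal G$, every free $v$ and all $a,b\in[q]$, the Gibbs laws of $I^{v=a}$ and $I^{v=b}$ have a coupling with expected Hamming distance at most $C$.

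**Theorem 4.** *Let $q\ge\Delta+1$, and let $\mathcal G$ be a class of finite simple graphs of maximum degree at most $\Delta$ that has coupling independence at each $x\in[0,1]$. Then the polynomials $\widehat Z_G^\tau$, for all $G\in\mathcal G$ and all $\tau$, have a common zero-free neighbourhood of $[0,1]$.*

This contains [SS, Theorem 3.1], which also assumes closure under induced subgraphs and a uniform constant on compact subintervals of $(0,1]$. The choice of a sphere with few disagreements is taken from [CFGZZ, SS].

*Proof.* Fix $x$ and its constant $C$. Implicit constants, and $\eta$, may now also depend on $C$. For instances on graphs in $\mathcal G$, we show by induction on the number of free vertices that $Z_I\ne0$ on $D$ and
$$
|h_{I^{v=a}}-h_{I^{v=b}}|\le\eta\qquad(v\text{ free},\ a,b\in[q]).
$$
With no free vertices this is trivial. Otherwise nonvanishing follows from the inequality by Lemma 2 and (1), so we prove the inequality.

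Let $(X,Y)$ be the given coupling. Let $T_r$ be the sphere of radius $r$ about $v$ in the graph induced by the free vertices. The spheres are disjoint, so for some $1\le r\le\lceil2C\rceil+1$ the expected number of disagreements on $T_r$ is at most $\frac12$.

The set $U=T_1\cup\dots\cup T_r$ has bounded size. Let $I_{c,\xi}$ be obtained by pinning $v$ to $c$ and $U$ to $\xi\in[q]^U$. Then
$$
Z_{I^{v=c}}=\sum_\xi z^{\gamma(c,\xi)}Z_{I_{c,\xi}}
$$
with bounded nonnegative exponents. Among the newly pinned vertices, only those of $T_r$ can have free neighbours. So $h_{I_{c,\xi}}=H(\xi|_{T_r})$ for a function $H$ that does not depend on $c$.

Changing one colour on $T_r$ changes $H$ by at most $\eta$. This is the inductive hypothesis for the instance with that vertex unpinned, which is smaller than $I$ because $v$ is still pinned. Lemma 2 therefore applies, and its probabilities $\pi_\xi$ are the Gibbs marginals on $U$. It gives
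$$
|h_{I^{v=a}}-h_{I^{v=b}}|\lesssim\mathbb E\,\big|H(X|_{T_r})-H(Y|_{T_r})\big|\le\eta/2 .
$$
For small $\eta$ this closes the induction. The union of the resulting discs over all $x\in[0,1]$ is an open zero-free set containing $[0,1]$. ∎
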